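\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bD}{\mathbf D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\operatorname{Sp}}
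\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Asymptotic completeness with arbitrary charges]{Asymptotic completeness with arbitrary charges in massive local relativistic QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{local quantum field theory, asymptotic completeness, stress-energy tensor, superselection sectors, particle weights}
\subjclass[2020]{81T05, 81U99}

\begin{abstract}
We prove that every Haag-Kastler theory in four spacetime dimensions with a mass gap and a local stress-energy tensor has a complete particle interpretation. Its Hilbert space is spanned by states which, at late times, cannot be distinguished from finitely many freely moving stable massive particles. The particles may carry any charges, and their mass shells need not be isolated. Nothing is assumed about the superselection structure, the phase space or the existence of particles. The charged representations are constructed in the proof, by using the stress-energy tensor to move outgoing clusters apart.
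\end{abstract}
\maketitle

\section{Introduction}

Does every state of a massive quantum field theory (QFT) eventually break up into stable particles? The question goes back to Haag and Swieca \cite{HS65} and is described as open in the survey \cite{BD}. Asymptotic completeness (AC) has been established for two-dimensional models with factorizing $S$-matrices \cite{Le08} and in the two- and three-particle regions of $P(\phi)_2$ \cite{SZ76,CD82}. Dybalski and G\'erard \cite{DG14} single out three obstacles to a general theorem:

(1) Pairs of charged particles occur in the vacuum sector $\cH$, but not in its subspace $\cH^+$ of Haag-Ruelle states. So $\cH^+=\cH$ is false in general, and a correct statement must involve sectors which are not known in advance.

(2) Generalized free fields satisfy the axioms and may have no particles at all.

(3) The convexity arguments of $N$-body quantum mechanics \cite{SS87,Gr90,Ya93} break down for three or more particles with relativistic dispersion.

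These authors prove that certain products of Araki-Haag detectors \cite{AH67} converge, and that their ranges span the multiparticle part of $\cH^+$. This yields a criterion for AC, whose verification they leave open. Kruse \cite{Kr24} treated single detectors below the three-particle threshold. In another direction, Buchholz \cite{Bu94} suggested that in the presence of a stress-energy tensor the energy-momentum of every state is carried by particles, in the weak sense of particle weights \cite{BPS91,Po04}. Dybalski \cite{Dy09} showed that non-zero weights exist if an additional integrability condition holds.

We show that a mass gap and a stress-energy tensor suffice for AC in a strong sense (Theorem~\ref{main}). For a total set of vectors $\Psi\in\cH$ there are commuting positive energy representations $\pi_1,\dots,\pi_n$ and a joint eigenvector $\psi$ of their mass operators such that
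\begin{equation}\label{intro}
\la\Psi,A_1(t)\cdots A_n(t)\Psi\ra-\la\psi,\pi_1(A_1(t))\cdots\pi_n(A_n(t))\psi\ra\to0,\qquad t\to\infty .
\end{equation}
The convergence is uniform over observables $A_j$ of norm one, localized in linearly expanding regions which exhaust velocity space. The possible masses form a countable set (Theorem~\ref{masses}). If the particles are neutral and have isolated mass shells, then $\Psi$ is a Haag-Ruelle state (Proposition~\ref{HR}).

Let us describe the argument. Because of the gap, a suitably smeared stress-energy tensor $\theta^{\mu\nu}$ annihilates the vacuum. We first show that such operators are integrable over space, and are dominated by energy decreasing operators up to very small errors. The three space dimensions enter here, through the Sobolev inequality. An analysis of particle weights then shows that the energy density is positive on large scales. From this we derive a \emph{local gap}: a large region containing less than a fixed amount of energy is empty, up to errors smaller than any prescribed inverse power of its size.

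Obstacle (2) is removed by a separability argument. Two states of finite energy which are close on a wedge are close on all of spacetime, and on a wedge all such states are normal. So there are only countably many particle masses, which leads to a Mourre estimate \cite{Mo81}.

For obstacle (3) we use that $\int\Phi\,\theta^{00}d^3x$ is a linear function of time as long as $\Phi$ is affine wherever there is energy. A smoothed maximum of finitely many such functionals is then almost convex in time. It plays the role of the functions of Graf and Yafaev \cite{Gr90,Ya93}.

Obstacle (1) is the reason why we never annihilate a particle. When a slab is empty, the momentum density can translate the two sides independently. Pushing them infinitely far apart produces two commuting representations, whatever charges the two sides carry, and a Deift-Simon operator \cite{DS77} compares their dynamics with the original one. The idea of moving a charge with the help of the mass gap is familiar from the work of Buchholz and Fredenhagen \cite{BF82}.

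We describe charged particles through observables only. We do not construct charged fields or determine statistics, and we do not identify our charged scattering states with those built from the fields of \cite{BF82}. Massless theories are not covered. No interacting four-dimensional model satisfying our assumptions has been constructed, so the result is a structural one.

The paper is organized as follows. Section~\ref{frame} states the assumptions and results, and Section~\ref{prelim} collects basic estimates. Positivity, the local gap and the Mourre estimate are proved in Sections~\ref{pos}, \ref{locgap} and \ref{massec}. Section~\ref{propsec} contains the propagation estimate and Section~\ref{sepsec} the separation of clusters. The main theorem is proved in Section~\ref{final}. The integrability estimate is proved in the appendix.

\section{Framework and results}\label{frame}

\subsection{Nets of local observables}
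Let $\cO\mapsto\mathcal R(\cO)$ be a net of von Neumann algebras on a separable Hilbert space $\cH$, indexed by the open bounded subsets of $\R^{1+3}$. We assume isotony, locality, and covariance under a continuous unitary representation $U(t,x)=e^{i(tH-x\cdot\bP)}$. We write $P=(H,\bP)$, $A(a)=U(a)AU(a)^*$, $A(x)=A(0,x)$ and $A(t)=A(t,0)$. Let $G_\mu=\{p:p^0\ge(\bp^2+\mu^2)^{1/2}\}$ and $V_+=G_0$. In units in which the mass gap is one, our two further assumptions are:

\smallskip
\noindent\textbf{(G)} $\Sp U\subset\{0\}\cup G_1$. The eigenvalue $0$ is simple, and its eigenvector $\Omega$ is cyclic. We put $\omega_0=\la\Omega,\cdot\,\Omega\ra$.

\smallskip
\noindent\textbf{(T)} There are symmetric operators $T^{\mu\nu}=T^{\nu\mu}$ on $C^\infty(H)$ which leave this domain invariant and whose closures are affiliated with some $\mathcal R(\cO)$. They satisfy $\omega_0(T^{\mu\nu})=0$, $\partial_\mu T^{\mu\nu}(a)=0$ weakly, and
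\[
\int\la\Psi,T^{0\mu}(x)\Psi\ra\,d^3x=\la\Psi,P^\mu\Psi\ra
\]
for all $\Psi=A_g\Omega$ with $A$ local and $\hat g\in C_0^\infty$. Here $A_g=\int g(a)A(a)d^4a$.

\smallskip
Thus $T^{\mu\nu}$ is the usual stress-energy tensor, smeared with one test function of integral one. Lorentz covariance is not needed. Free massive fields and their gauge invariant subtheories are examples. We let $\fA(\cO)$ be the set of $A\in\mathcal R(\cO)$ with $a\mapsto A(a)$ norm continuous, and $\fA$ the $C^*$-algebra generated by these sets.

\subsection{Relevant classes of observables}
Let $\Pi_E=1_{[0,E]}(H)$, $\cH_E=\Pi_E\cH$, $\cH_c=\bigcup_E\cH_E$ and $\|A\|_E=\|A\Pi_E\|$. The \emph{transfer} of an operator is the support of the Fourier transform of $a\mapsto A(a)$. The sign is chosen so that $A$ shifts the spectrum of $P$ by elements of its transfer. By $\cO_r$ we denote the double cone of radius $r$.

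\begin{definition}\label{defP}
$\cP$ is the $*$-algebra of operators $A$ on $\cH_c$ with compact transfer for which there are $A_r\in\fA(\cO_r)$, $r\ge1$, such that for all $E$ and $N$
\[
\|A_r\|\le cr^k,\qquad \|A-A_r\|_E+\|A^*-A_r^*\|_E\le c_{E,N}r^{-N}.
\]
We set $\cL=\{L\in\cP:L\Omega=0\}$. By $\cC$ we denote the set of $C\in\cP$ with $\omega_0(C)=0$ and transfer in $\{|q|<1\}$.
\end{definition}

By (G), $\cC\subset\cL\cap\cL^*$, and $A-\omega_0(A)\in\cL+\cL^*$ for all $A\in\cP$. Fix a real $g$ with $\int g=1$ and $\hat g\in C_0^\infty(|q|<1/8)$, and put $\theta^{\mu\nu}=T^{\mu\nu}_g$. Then $\theta^{\mu\nu}\in\cC$. Indeed, all powers of $T=T^{\mu\nu}$ are bounded on $\cH_E$ by the closed graph theorem. So the local operators $\bar T1_{[0,r]}(|\bar T|)$ and their adjoints approximate $T$ on $\cH_E$ faster than any power of $r$.

\subsection{Physical representations}
Let $\mathcal S_E$ be the weak$^*$ closure of the set of states of $\fA$ given by density matrices on $\cH_E$. It contains the charged states which remain when compensating charges are sent to infinity.

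\begin{definition}
A \emph{physical representation} is a representation $\pi$ of $\fA$ on a Hilbert space $\cK$, together with a continuous unitary representation $\hat U$ implementing the translations, with spectrum in $V_+$. We require that, for some \emph{offset} $E_0$ and all $E$, the unit vectors in $\cK_E=1_{[0,E]}(\hat H)\cK$ induce states in $\mathcal S_{E+E_0}$. The representation is \emph{normalized} if $\hat P^\mu=\int\pi(\theta^{0\mu}(x))d^3x$.
\end{definition}

Here $\pi$ is extended to $\cP$, acting on $\cK_c=\bigcup_E\cK_E$, by $\pi(A)=\lim\pi(A_r)$. Every inequality between elements of $\cP$ or $\fA$ which holds on $\cH_{E+E_0}$ then holds on $\cK_E$. We usually omit the symbol $\pi$. Convergence of the integral, and the fact that normalization is no restriction, are shown below. In a normalized representation we write $U,P$ for $\hat U,\hat P$, and $M=(H^2-\bP^2)^{1/2}$. A \emph{particle} is an eigenvector of $M$ with positive eigenvalue in such a representation.

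\subsection{Results}
Assumptions (G) and (T) are in force throughout.

\begin{theorem}\label{masses}
The set $\Sigma$ of masses of all particles, in all normalized physical representations, is countable.
\end{theorem}

For a compact convex $K\subset\R^3$ let $\fA(K)$ be the algebra of the open causally complete region with base $K$ at time zero.

\begin{definition}\label{out}
A vector $\Psi\in\cH_c$ is an \emph{outgoing $n$-particle state} if there are commuting normalized physical representations $\pi_1,\dots,\pi_n$ on a Hilbert space $\cK$, a vector $\psi\in\cK$, and disjoint open convex sets $V_1,\dots,V_n$ with dense union in $\R^3$, such that:
\begin{enumerate}
\item $M_j\psi=\mu_j\psi$ with $\mu_j>0$, and the velocity $\bP_j/H_j$ of $\psi$ lies in $V_j$.
\item For all compact convex $K_j\subset V_j$ and all $a\in\R^4$,
\[
\Big\la\Psi,\prod_jA_j(t)\,U(a)\Psi\Big\ra-\Big\la\psi,\prod_j\pi_j(A_j(t))U_j(a)\,\psi\Big\ra\to0\qquad(t\to\infty),
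\]
uniformly over $A_j\in\fA(tK_j)$ with $\|A_j\|\le1$.
\end{enumerate}
\end{definition}

\begin{theorem}[Asymptotic completeness]\label{main}
The vacuum and the outgoing $n$-particle states, $n\ge1$, span a dense subspace of $\cH$. The same holds for incoming states.
\end{theorem}

\begin{proposition}\label{HR}
Suppose in Definition~\ref{out} that each $\pi_j$ is a multiple of the vacuum representation, and each $\mu_j$ is isolated in the mass spectrum of $\cH$. Then $\Psi$ is a Haag-Ruelle scattering state.
\end{proposition}

So in a theory with a stress-energy tensor, the criterion of \cite{DG14} can fail only because of further stable particles, which are charged or have embedded mass shells.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We work in an arbitrary physical representation, and $\Pi_E$, $\|\cdot\|_E$ refer to $\hat H$. Constants $c$ and exponents $k$ may change from line to line. The constants may depend on energy bounds and offsets, but not on the sets $X\subset\R^3$ below.
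\begin{itemize}
\item[-] $\Psi_t=e^{-it\hat H}\Psi$, $q_v=q^0-v\cdot\bq$ and $\phi_r=\phi(\cdot/r)$.
\item[-] $C[h]=\int h(x)C(x)d^3x$, $P^\mu[h]=\theta^{0\mu}[h]$ and $H[h]=P^0[h]$.
\item[-] $\|C\|_{1,E}$ is the supremum of $\int|\la\Phi,C(x)\Psi\ra|d^3x$ over unit vectors in $\cK_E$.
\item[-] $|\Psi|_X=\sup\{\|\theta^{\mu\nu}[h]\Psi\|:|h|\le1_X,\ 0\le\mu,\nu\le3\}$.
\item[-] $X_R$ is the $R$-neighbourhood of $X$. A \emph{cutoff for $X$ at scale $R$} is a smooth $0\le\chi\le1$ with $\chi=1$ on $X_R$ and $|\nabla\chi|\le c/R$.
\item[-] $Z^f=f(\hat H)Zf(\hat H)$. Here $f\in C_0^\infty$, $0\le f\le1$, equals one on an interval $[0,E']$ containing the energies under consideration, with a margin.
\item[-] An operator is \emph{$r$-localized} if its approximants $A_\rho$ have errors $c_{E,N}(\rho/r)^{-N}$.
\item[-] $\cB_\delta$ is the set of $\delta^{-2}$-localized $B\in\fA$ with $\|B\|\le1$ and transfer in $\{\delta\le|q|\le c,\ \dist(q,V_+)\ge|q|/100\}$.
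\item[-] Limits of bounded sequences are taken along a fixed free ultrafilter. The \emph{ultrapower} of $\cK$ is the completion of the space of bounded sequences of uniformly bounded energy, modulo null sequences. It carries a physical representation.
\end{itemize}

\subsection{Integrability of detectors}
The following is proved in the appendix.

\begin{proposition}\label{int}
\begin{enumerate}
\item For $C\in\cC$ and $L\in\cL$, the norms $\|C\|_{1,E}$ and $\|L^*L\|_{1,E}$ are finite. They are bounded polynomially in finitely many of the constants in Definition~\ref{defP}.
\item There is $k$ such that for $\Psi\in\cK_E$, small $\delta>0$, and all $X$ and $N$,
\[
|\Psi|_X\le c\delta^{-k}\sup_{B\in\cB_\delta}\|B(\cdot)\Psi\|_{L^2(X_{\delta^{-2}};\cK)}+c_N\delta^N\|\Psi\| .
\]
\item Let $\bar\cL$ be the completion of $\cL$ in the seminorms $\|L^*L\|_{1,E}^{1/2}$. A symmetric $C\in\cC$ with transfer in an open ball around $0$ is a sum of bounded self-adjoint $C_n\in\cC$ with transfer in that ball. They satisfy $\sum_n\||C_n|\|_{1,E}<\infty$, and $F(C_n)\in\bar\cL$ for every H\"older continuous $F$ with $F(0)=0$.
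\end{enumerate}
\end{proposition}

By (1) and the Orlicz-Pettis theorem, $C[h]$ converges strongly on $\cK_c$ for bounded $h$, and $|\Psi|_{\{|x|\ge r\}}\to0$ as $r\to\infty$. Also $\|L(x)\Psi\|\to0$ as $|x|\to\infty$, so $A(x)\to\omega_0(A)$ weakly for $A\in\fA$. By (T) the vacuum representation is normalized. Hence $\int[\theta^{0\mu}(z),A]d^3z=[P^\mu,A]$ holds in $\cP$, and therefore in all physical representations.

\begin{lemma}\label{comm}
\begin{enumerate}
\item We have $\|[\hat P^\mu,P^\nu[\psi]]\|_E\le c\|\nabla\psi\|_\infty$ and
\[
\|[P^\mu[\phi],P^\nu[\psi]]\|_E\le c(\|\nabla\phi\|_\infty\|\psi\|_\infty+\|\phi\|_\infty\|\nabla\psi\|_\infty).
\]
\item Let $A$ be $R^{3/4}$-localized, and let $\phi$ be bounded and constant within distance $R$ of $x$. Then, on $\cK_E$,
\[
[P^\mu[\phi],A(x)]=\phi(x)[\hat P^\mu,A(x)]+O(R^{-\infty}).
\]
For $A\in\cL$ this holds in $L^2$ over any set of such $x$. For $A\in\cC$ it holds after integration against a bounded function.
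\item If $\|\nabla\phi\|_\infty\le1/R$ and $Z=P^\mu[\phi]^f$, then $\|(1-\Pi_{E+2j})e^{isZ}\Pi_E\|\le c_j(|s|/R)^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\[
[P^\mu[\phi],A(x)]=\phi(x)[\hat P^\mu,A(x)]+\int(\phi(x+z)-\phi(x))\,[\theta^{0\mu}(z),A](x)\,d^3z .
\]
The commutators in the integral decay rapidly in $z$. So Proposition~\ref{int}(1) gives (2), and together with the conservation law it gives (1).

For (3), take a smooth $g$ which vanishes below $E+2j-1$ and equals one above $E+2j$. Then $[g(\hat H),Z]$ is $O(1/R)$ and vanishes on $\cK_{E+2j-2}$. Duhamel's formula and induction on $j$ give the claim.
\end{proof}

\subsection{Almost commuting operators}\label{calc}
Let $Z_1,\dots,Z_n$ be self-adjoint, with $\|Z_j\|\le c$ and $\|[Z_i,Z_j]\|\le\hbar$. For smooth $g$, cut off outside a large ball, put $g(Z)=\int\hat g(\xi)e^{i\xi\cdot Z}d\xi$. By Duhamel's formula this calculus is multiplicative up to $O(\hbar)$. It obeys the chain rule up to $O(\|[Z_i,\dot Z_j]\|)$.

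Suppose that $Z$ satisfies finitely many linear inequalities, and that $g$ vanishes near the set which they define. Then a partition of unity shows that $g(Z)=O(\hbar)$.

We also use \emph{joint measurements}. Take a real $u\in C_0^\infty(\R)$ with $\int u^2=1$, let $\eta=\hbar^{1/2}$, and put
\[
(V\Psi)(z)=\eta^{-n/2}u\Big(\frac{Z_n-z_n}{\eta}\Big)\cdots u\Big(\frac{Z_1-z_1}{\eta}\Big)\Psi .
\]
Each factor is an isometry whose commutator with $Z_j$ is $O(\hbar/\eta)$. So $V:\cK\to L^2(\R^n;\cK)$ is an isometry, and
\begin{equation}\label{meas}
\|z_jV-VZ_j\|+\|(z_j-Z_j)V\|\le cn\hbar^{1/2}.
\end{equation}
We regard $\|V\Psi(z)\|^2dz$ as the distribution of the outcome $z$. In particular, $g(Z)\ge-c\hbar^{1/2}$ if $g\ge0$.

\section{Positivity of the energy density}\label{pos}

\subsection{The local generators}
In a physical representation put $P^\mu=P^\mu[1]$. These operators commute with each other and with $\hat U$. They generate a group $U$ in $\pi(\fA)''$ which implements the translations, and $P-\hat P$ commutes with $\pi$.

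\begin{proposition}\label{gap}
On a spectral subspace where $P-\hat P$ is bounded, $\Sp U\subset\{0\}\cup G_{\mu_0}$ for some $\mu_0>0$. So $(\pi,U)$ is a normalized physical representation there. The $U$-invariant vectors generate a multiple of the vacuum representation.
\end{proposition}
\begin{proof}
For $|v|<1$ let $h(v)=\inf\Sp P_v$. This is a finite concave function. Let $\Psi$ be a unit vector on which $P_v\le h(v)+\eps$; its energy is bounded uniformly for $\eps\le1$. Put $G=H[x_j\chi_R]^f$, where $\chi\in C_0^\infty$ equals one near $0$. As $R\to\infty$,
\[
\la\Psi,i[P_v,G]\Psi\ra\to\la\Psi,(P^j-v_jH)\Psi\ra,
\]
while $\|[G,[G,P_v]]\|$ stays bounded by Lemma~\ref{comm}. The expectation of $P_v$ in $e^{i\eta G}\Psi$ is at least $h(v)$ for every $\eta$. Hence $|\la\Psi,(P^j-v_jH)\Psi\ra|\le c\sqrt\eps$.

So the closed convex hull of $\Sp U$ contains a point $p$ with $p_v=h(v)$ and $\bp=vp^0$. Then $-\bp=-vh(v)/(1-v^2)$ is a supergradient of $h$ at $v$. It follows that $h(v)=h(0)\sqrt{1-v^2}$. Concavity gives $h(0)\ge0$, and thus $\Sp U\subset G_{h(0)}$.

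If $H\le\delta/1000$ on $\Psi$, then $B\Psi=0$ for all $B\in\cB_\delta$. Proposition~\ref{int}(2) then gives $\|H\Psi\|\le c\delta^2\|\Psi\|$. So $H$ has no spectrum in some interval $(0,\mu_0)$.

An invariant vector induces $\omega_0$, because $A(x)\to\omega_0(A)$ weakly. On the complement of the subrepresentation generated by such vectors, the first part applies with $h(0)\ge\mu_0$.
\end{proof}

\subsection{Particle weights}
Fix unit vectors $\Psi_n\in\cK_E$, times $T_n\to\infty$, and functions $0\le\chi_n\le1$ with $\|\nabla\chi_n\|_\infty\to0$. For $C$ with $\|C\|_{1,E}<\infty$ put
\[
w(C)=\lim_n\frac1{T_n}\int_0^{T_n}dt\int d^3x\,\chi_n(x)\la\Psi_n,C(t,x)\Psi_n\ra .
\]
This functional is translation invariant. It is a particle weight in the sense of \cite{BPS91,Po04}. For $C_i\in\cC$ and Schwartz functions $\phi_i$, Fourier expansion of the $\phi_i$ gives
\begin{equation}\label{fourier}
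|w(C\,C_1[\phi_1]\cdots C_m[\phi_m])|\le\|C\|_{1,E'}\prod_ic\|\hat\phi_i\|_1\|C_i\|_{1,E'},
\end{equation}
where $E'$ is $E$ plus the sum of the energy transfers. Note that $\|\widehat{\phi_r}\|_1$ does not depend on $r$.

The form $\la L|L'\ra=w(L^*L')$ on $\bar\cL$ defines a Hilbert space $\cK_w$. On it we set $A|L\ra=|AL\ra$ and $U_w(a)|L\ra=|L(a)\ra$. The generator $P_w$ of $U_w$ has spectrum in $V_+-(2E,0)$. The state induced by $|L\ra$ is a limit of averages of states of bounded energy. So $\cK_w$ is a physical representation, with $\hat P=P_w+(2E,0)$. Put $Z=P-P_w$.

\begin{proposition}\label{weight}
$Z$ is bounded. There is a finite measure $\varrho\ge0$ on some $G_{\mu_0}$, $\mu_0>0$, which is absolutely continuous with respect to the spectral measure of $Z$ and satisfies
\begin{equation}\label{rho}
w(\theta^{\mu\nu})=\int\frac{p^\mu p^\nu}{p^0}\,d\varrho,\qquad
\lim_{r\to\infty}w\big(\theta^{0\mu}g(P[\phi_r])\big)=\int p^\mu g(\phi(0)p)\,d\varrho
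\end{equation}
for all polynomials $g$ and Schwartz functions $\phi$.
\end{proposition}
\begin{proof}
\emph{Step 1.} For $L\in\cL$ we have $LP^\mu[\phi_r]=P^\mu[\phi_r]L-[P^\mu[\phi_r],L]$, and the commutator tends to $\phi(0)[P^\mu,L]$ in $\cL$. By \eqref{fourier} and induction on the degree of $g$,
\begin{equation}\label{Z}
|L\,g(P[\phi_r])\ra\to g(\phi(0)Z)|L\ra .
\end{equation}
The limit is unchanged if $\theta$ is smeared further with a function of integral one. For a monomial of degree $2m$ we may therefore assume that $\theta$ has transfer at most $1/(2m)$. Then \eqref{fourier} gives $\|(Z^\mu)^m|L\ra\|\le c_Lc^m$. So $Z$ is bounded, and Proposition~\ref{gap} applies to $\cK_w$.

\emph{Step 2.} For an absolutely convergent sum $C=\sum L_n^*L_n'$ with $L_n,L_n'\in\bar\cL$, define a measure by $\lambda_C(g)=\sum\la L_n|g(Z)|L_n'\ra$. By Proposition~\ref{int}(3), every $C\in\cC$ has this form. From \eqref{fourier} and \eqref{Z} we get, for polynomials $g$,
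\begin{equation}\label{lam}
w(Cg(P[\phi_r]))\to\lambda_C(g(\phi(0)\,\cdot)),\qquad
\lambda_{CP^\mu[\phi_r]}(g)\to\phi(0)\lambda_C(p^\mu g).
\end{equation}
Hence $\lambda_C$ depends only on $C$. It is linear and translation invariant in $C$, and $\lambda_C(1)=w(C)$.

\emph{Step 3.} We show that $\lambda_C$ is carried by $G_{\mu_0}$ for symmetric $C\in\cC$. Let $A$ be either $\{0\}$ or a small ball around a point outside $\{0\}\cup G_{\mu_0}$. By translation invariance we may assume that $C$, and hence each $C_n$, has transfer as small as we like.

In the second case $1_A(Z)|C_n\ra=0$, because $P=Z+P_w$ has no spectrum near $A$. In the first case $P=P_w$ is small on this vector, so $P_w=0$ on it. Then it vanishes as well, since $\||C_n[\phi_r]\ra\|\le cr^{3/2}$ by \eqref{fourier}. Thus $\lambda_{C_n^2}(A)=0$.

Now $\eps^{1/2}|C_n|^{1/2}+\eps^{-1}C_n^2\pm C_n$ is the square of an element of $\bar\cL$. Letting $\eps\to0$ gives $\lambda_{C_n}(A)=0$.

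\emph{Step 4.} Write $\lambda^{\mu\nu}=\lambda_{\theta^{\mu\nu}}$. For even $\phi$, translation invariance lets us move $\phi_r$ from one factor of $\theta^{0\mu}P^\nu[\phi_r]$ to the other. So \eqref{lam} gives $p^\nu\lambda^{0\mu}=p^\mu\lambda^{0\nu}$.

Next let $\phi=\varphi*\varphi$ with $\varphi$ real and even. Then $\lambda_{\theta^{00}H[\phi_r]}=r^{-3}\lambda_{H[\varphi_r]^2}\ge0$, so $p^0\lambda^{00}\ge0$.

Finally, let $\xi=x_j\phi_r$ with $\phi(0)=1$. The time derivative of $\theta^{0i}H[\xi]$ has measure zero. By the conservation law and translation invariance, this says that $\sum_l\theta^{li}H[\partial_l\xi]$ and $\sum_l\theta^{0i}P^l[\partial_l\xi]$ have the same measure. As $r\to\infty$ we obtain $p^0\lambda^{ij}=p^j\lambda^{0i}$. So $\varrho=\lambda^{00}/p^0$ has the stated properties.
\end{proof}

\begin{corollary}\label{gard}
Let $|v|\le1$ and $0\le\chi\le1$. Then $P_v[\chi]\ge-o(1)$ on $\cK_E$ as $\|\nabla\chi\|_\infty\to0$.
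\end{corollary}
\begin{proof}
Otherwise take violating sequences $\Psi_n,\chi_n$ and $T_n=\min(n,\|\nabla\chi_n\|_\infty^{-1/2})$. By the conservation law, $P_v[\chi_n]$ changes by $o(1)$ during the time $T_n$. Hence $\int p_v\,d\varrho<0$, which is impossible.
\end{proof}

\section{Regions of small energy}\label{locgap}

\begin{theorem}[Local gap]\label{lg}
For all $E$ and $N$ there are $\delta_0>0$ and $f$ with the following properties. Fix a smooth $0\le\kappa\le1$ which equals one on $(-\infty,\delta_0]$ and vanishes on $[2\delta_0,\infty)$. Let $R$ be large, $\chi$ a cutoff for $X$ at scale $R$, and $\Psi\in\cK_E$ a unit vector.
\begin{enumerate}
\item $|\kappa(H[\chi]^f)\Psi|_X\le cR^{-N}$.
\item $|\hat U(a)\Psi|_X\le c\|H[\chi]\Psi\|+cR^{-N}$ for $|a|\le R^{1/2}$.
\item There is a contraction $\kappa_X$, with transfer in $\{|q|\le R^{-1/3}\}$, such that
\[
|\kappa_X\Psi|_X\le cR^{-N},\qquad\|(1-\kappa_X)\Psi\|\le c|\Psi|_{X_{4R}}+cR^{-N}.
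\]
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\sH=H[\chi]^f$, $\gamma=1/20$ and $J=\lceil\log R\rceil$. Choose $\chi_1,\dots,\chi_J=\chi$ such that $\chi_1$ is a cutoff for $X$ at scale $R/2$, and $\chi_{i+1}$ is a cutoff for $\supp\chi_i$ at scale $R/(10J)$.

\emph{Step 1: a power bound.} Given $E_1$, let $f=1$ on $[0,E_1+4]$. We claim that, for small $\delta_0$ and any smooth bounded $\kappa'$ supported in $(-\infty,5\delta_0)$,
\begin{equation}\label{power}
\|P^\mu[\chi_1]\kappa'(\sH)\|_{E_1}\le cR^{-\gamma}.
\end{equation}

Call $(e,p_1,\dots,p_J)$ a \emph{point} if some unit vector $\Psi$ with energy in $\supp f$ is an eigenvector of $\hat H$ and the $P[\chi_i]$ with these eigenvalues, up to errors $R^{-1/4}$. By \eqref{meas}, a joint measurement of the cut-off operators in a state of energy at most $E_1+2$ gives a point with probability $1-O(R^{-1/3})$. So it suffices to show that no point satisfies
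\begin{equation}\label{bad}
e\le E_1+\tfrac12,\qquad p_J^0\le6\delta_0,\qquad |p_1|\ge R^{-\gamma}.
\end{equation}
By Corollary~\ref{gard}, $p_i$ and $p_J-p_i$ lie within some $\eps_R=o(1)$ of $V_+$.

Consider a point with $e\le E_1+1$ and $R^{-\gamma}\le\lambda:=|p_i|\le\lambda_*$ for some $i<J$. Put $\delta=\lambda^{1/K}$. Here $K$ is large and $\lambda_*$ is small. Let $X'$ be the $\delta^{-2}$-neighbourhood of $\supp\chi_i$. Proposition~\ref{int}(2) provides $B\in\cB_\delta$ with $\|B(\cdot)\Psi\|_{L^2(X')}\ge\lambda\delta^k$.

Split $B$ into $O(\delta^{-16})$ pieces $B_q$ with transfer within $\delta^4$ of $q$. For one of them, $\Xi=B_q(\cdot)\Psi\in L^2(X';\cK)$ obeys the same lower bound with a larger $k$. Let $Y$ be $\hat H$ or $P^\mu[\chi_l]$ with $l>i$, and let $y$ be its approximate eigenvalue. Lemma~\ref{comm}(2) gives
\begin{equation}\label{binom}
(Y-y-q^\mu)^j\Xi=\sum_m\binom jm\big((\operatorname{ad}\hat P^\mu-q^\mu)^mB_q\big)(\cdot)\,(Y-y)^{j-m}\Psi+O(R^{-\infty}).
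\end{equation}
For $j=K$ the norm of this vector is at most $c_K\delta^{-k}\lambda^4$. This is at most $\lambda^2\|\Xi\|$ if $K\ge4k$ and $\lambda_*$ is small. Log-convexity of moments gives $\|(Y-y-q^\mu)\Xi\|\le\delta^2\|\Xi\|$. So for some $x$, the vector $\Xi(x)$ is an approximate eigenvector of $\hat H$, $P[\chi_{i+1}]$ and $P[\chi_J]$. Its eigenvalues are shifted by $q$, with relative errors $c\delta^2$.

If $|p_{i+1}|\ge|q|/1000$, we keep the old point. Otherwise $p_{i+1}+q$ has distance at least $|q|/200$ from $V_+$, and Corollary~\ref{gard} forces $|q|=O(\eps_R)$. A measurement in $\Xi(x)$ then gives a new point. In it $|p_{i+1}|$ is comparable to $|q|$, and $e$ and $p_J$ have changed by $O(|q|)$. In both cases we end with a point for which $|p_{i+1}|\ge c\delta\ge2\lambda$.

Start from \eqref{bad} and iterate. The numbers $|p_i|$ at least double at each step, so the total change of $e$ and $p_J$ is $O(\eps_R)$. Hence $|p_i|\le2p_J^0+o(1)\le13\delta_0$ throughout. If $13\delta_0\le\lambda_*$, the iteration can always be continued. But $2^{J-1}R^{-\gamma}>\lambda_*$. This contradiction proves \eqref{power}.

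\emph{Step 2: proof of (1).} Fix a large $j$, then a much larger $N'$, and take $E_1=E+cjN'$. Let $Q=P_v[\chi_1]$, with $\theta$ smeared further so that its transfer is at most $\delta_0/(10j)$. By the conservation law this changes $Q$ by $O(1/R)$.

Let $A$ be $Q$, or $B(x)$ with $x\in X_{R/4}$ and $B$ an $R^{1/2}$-localized element of $\cL$. By Lemma~\ref{comm}(2),(3),
\[
e^{is\sH}Ae^{-is\sH}=A(s)+O(R^{-N'}),\qquad|s|\le R^{1/2},
\]
on vectors of energy at most $E_1-cN'$. So, up to errors $O(R^{-N'})$, the operator $A$ shifts the spectrum of $\sH$ by at most twice its energy transfer. For $\Psi'=\kappa(\sH)\Psi$ we can thus apply \eqref{power} repeatedly:
\[
\|Q^m\Psi'\|\le cR^{-\gamma m}+O(R^{-N'}),\qquad m\le j .
\]

Let $\delta=R^{-\gamma/2}$. Split $B\in\cB_\delta$ into pieces $B_q$ with transfer within $R^{-\gamma}$ of $q$. For each piece choose $|v|\le1$ with $q_v\le-|q|/200$. Let $\Xi_m=(Q-q_v)^mB_q(\cdot)\Psi'\in L^2(X_{R/4};\cK)$. The expansion \eqref{binom}, with $y=0$, gives $\|\Xi_j\|\le cR^{k-\gamma j}$. On the other hand,
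\[
\|\Xi_{m+1}\|\ge c\delta\|\Xi_m\|-O(R^{k-N'}).
\]
This follows from Corollary~\ref{gard} if $|q|\ge\delta_0/2$, and from \eqref{power} otherwise. Hence $\|\Xi_0\|\le cR^{k-\gamma j/2}$. Proposition~\ref{int}(2) now gives (1), if $j$ is large enough.

\emph{Step 3.} Since $1-\kappa(s)\le c|s|$, (1) implies (2) for $a=0$. Space translations are harmless. For time translations, the conservation law and the case $a=0$ give
\[
\|H[\chi']\Psi_t\|\le\|H[\chi']\Psi\|+\frac{c|t|}R\sup_{|t'|\le|t|}\|H[\chi'']\Psi_{t'}\|+cR^{-N},
\]
where $\chi''$ is a cutoff for $\supp\chi'$. Iterating $2N$ times with nested cutoffs proves (2).

For (3), let $\chi$ be a cutoff for $X_R$ supported in $X_{3R}$. Average the translates of $\kappa(H[\chi]^f)$ against $R^{-4/3}g(a/R^{1/3})$, where $g\ge0$, $\int g=1$ and $\hat g\in C_0^\infty(|q|<1)$. Then use (1) and (2).
\end{proof}

\section{Particle masses and the Mourre estimate}\label{massec}

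In this section all representations are normalized.

\subsection{Localized vectors}
Let $\cD_N$ be the set of $\Phi\in\cK_c$ with $|\Phi|_{\{|x|\ge R\}}=O(R^{-N})$. It is invariant under $\cP$ and under $\pi(\fA)'$.

\begin{lemma}\label{loc}
\begin{enumerate}
\item $\cD_4$ is dense.
\item Suppose that $\cK$ has no invariant vectors. Let $Z=(Z^0,\mathbf Z)$ be commuting bounded self-adjoint operators in $\pi(\fA)'$, and let $\Phi\in\cD_4$. There is a finite measure $m$, absolutely continuous with respect to the spectral measure of $(M^2,Z)$, such that for all $\eps$ and all Borel sets $A$
\[
\|1(|\bP-\mathbf Z|\le\eps)\,1_A(M^2,Z)\Phi\|^2\le\eps^3m(A).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Given $\Psi\in\cK_c$, apply successively the operators $\kappa_X$ for $X=\{|x|\ge2^j\}$ and $R=2^j/20$, with $j\ge j_0$. The first step changes $\Psi$ by $o(1)$ as $j_0\to\infty$. The later steps change it by $O(2^{-4j})$. The energy increments are summable, and the limit lies in $\cD_4$.

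(2) For $N\ge2$ the operators $K_j=\lim_RH[x_j\chi_R]$ map $\cD_N$ to $\cD_{N-1}$, by a dyadic decomposition. The operators $i[H,H[x_j\chi_R]]$ and $i[P^l,H[x_j\chi_R]]$ converge strongly to $P^j$ and $\delta_{jl}H$. So for $F\in C_0^\infty$ we have, as forms on $\cD_2$,
\[
i[F(P,Z),K_j]=\big((p^0\partial_{p^j}+p^j\partial_{p^0})F\big)(P,Z).
\]
In the coordinates $(\bp,M^2)$ this vector field is $p^0\partial_{p^j}$, and $p^0\ge\mu_0$ on the spectrum.

Let $m_\Phi$ be the spectral measure of $(\bP,M^2,Z)$ in $\Phi$. Applying the identity three times shows that $\partial_{p^1}\partial_{p^2}\partial_{p^3}m_\Phi$ is a finite measure. It is a combination of spectral measures between the vectors obtained from $\Phi$ by applying the $K_j$. Integrating in $\bp$ gives $m_\Phi\le d^3\bp\otimes m$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{masses}}
Let $e$ be the first spatial unit vector, and $W_r=\{x_1<r-|t|\}$. We show first that the state $\omega_\Phi$ of a unit vector $\Phi\in\cD_4$, restricted to $\fA(W_r)$, is normal in the vacuum representation.

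Let $A\in\fA(W_{-r})$ with $\|A\|\le1$. In the derivative of $\omega_\Phi(A(-se))$, split $P^1=P^1[\chi]+P^1[1-\chi]$, where $\chi$ is supported in $|x|\le(r+s)/2$ and equals one for $|x|\le(r+s)/4$. The first part commutes with $A(-se)$ up to $O((r+s)^{-\infty})$. The second part is $O((r+s)^{-4})$ on $\Phi$. Since $\omega_\Phi(A(-se))\to\omega_0(A)$, the norm of $\omega_\Phi-\omega_0$ on $\fA(W_{-r})$ tends to zero as $r\to\infty$.

Let $z(W)$ be the central projection of $\pi(\fA(W))''$ onto the part disjoint from the vacuum representation. We have just seen that $z(W_{-r})\to0$ strongly. If $a$ is lightlike and $W+a\subset W$, then $U(sa)z(W)U(sa)^*=z(W+sa)\le z(W)$ for $s\ge0$. So $(1-z(W))U(sa)z(W)=0$ for $s\ge0$. The generator is semibounded, so by analyticity this holds for all $s$. Using both lightlike directions, we see that $z(W_r)$ does not depend on $r$. Hence it vanishes.

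Suppose now that there are uncountably many masses $\mu$, with unit eigenvectors $\Psi_\mu\in\cK_c^\mu$. Choose unit vectors $\Phi_\mu\in\cD_4$ with $\|\Phi_\mu-\Psi_\mu\|\le1/10$. Uncountably many of them share the same energy bound, offset and constant in the definition of $\cD_4$.

For any $r$, their restrictions to $\fA(W_r)$ lie in the separable predual of $\fA(W_r)''\subset B(\cH)$. So two of them, say $\Phi_1$ and $\Phi_2$, give states at distance less than $1/10$ on $\fA(W_r)$. In the direct sum of the two representations there is then a contraction $u$ in the commutant of $\fA(W_r)$ with $|\la\Phi_2,u\Phi_1\ra|\ge9/10$. Indeed, by \cite{Bur69,Al83} the supremum over such $u$ is at least $1-\frac12\|\omega_{\Phi_1}-\omega_{\Phi_2}\|$.

The operator $u_s=U(se)uU(se)^*$ commutes with $\fA(W_{r+s})$. The same splitting of $P^1$ as above gives $\frac d{ds}\la\Phi_2,u_s\Phi_1\ra=O((r+s)^{-4})$. If $r$ was chosen large, a weak limit point $u_\infty$ satisfies $|\la\Phi_2,u_\infty\Phi_1\ra|\ge1/2$. But $u_\infty$ commutes with $\fA$, and hence with $M$. So $\la\Psi_2,u_\infty\Psi_1\ra=0$, which is a contradiction. \qed

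\subsection{The Mourre estimate}
\begin{proposition}\label{shell}
The measure $\varrho$ of Proposition~\ref{weight} is carried by the mass shells with masses in $\Sigma$.
\end{proposition}
\begin{proof}
Let $A$ be the complement of these shells in $G_{\mu_0}$. In $\cK_w$ write $Z^2$ for the Minkowski square, and let $\cK_A$ be the spectral subspace $\{Z\in A,\ M^2=Z^2\}$.

We show first that $\cK_A=0$. Otherwise take $0\ne\Phi\in\cK_A$ of bounded energy. Choose $r_j\to\infty$ with $\sum_{j,\mu}j\|P^\mu[1-\chi_{r_j}]\Phi\|^2<\infty$. Put $\Phi_\eps=1(|Z^2-s|\le\eps)\Phi$. Since $Z$ commutes with $\pi$, the differentiation theorem for measures applies. It shows that for almost every $s$, with respect to the spectral measure of $\Phi$, the same sum for $\Phi_\eps/\|\Phi_\eps\|$ stays bounded as $\eps\to0$.

These vectors define a unit vector in the ultrapower on which $P=\hat P$. It is an eigenvector of $M^2$ with eigenvalue $s$. So $\sqrt s\in\Sigma$ for almost every $s$, contrary to $Z\in A$.

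Next let $\xi_r=1_A(Z)|H[\phi_r]\ra$, where $\phi(0)=1$ and $\hat\phi\in C_0^\infty$. We smear $\theta$ so that its transfer is less than $\mu_0/2$. Then $\xi_r$ has no component in the vacuum subrepresentation, and $|\bP_w|\le c/r$ on it. By \eqref{fourier} and the conservation law, $\|\xi_r\|\le cr^{3/2}$ and $\|H_w\xi_r\|\le cr^{1/2}$.

Split $\xi_r$ according to whether $|H_w|\le r^{-1/2}$. For $\Phi\in\cD_4$, Lemma~\ref{loc}(2) gives
\[
|\la\Phi,\xi_r\ra|\le c\,m\big(Z\in A,\ |M^2-Z^2|\le cr^{-1/2}\big)^{1/2}+cr^{-1/2}.
\]
This tends to zero because $\cK_A=0$. Take $\Phi=L^*\Phi'$ with $L\in\cL$ and $\Phi'\in\cD_4$. By \eqref{Z} we get $\la\Phi'|1_A(Z)Z^0|L\ra=0$. Hence $1_A(Z)=0$.
\end{proof}

Let $\mathcal T$ be the countable set of finite sums of elements of $\Sigma$. Let $S=\sum_i\theta^{ii}[1]$.

\begin{proposition}\label{mourre}
Let $p\in\Sp U\setminus\{0\}$ have mass outside $\mathcal T$. Then $S-\bP^2/H\ge c>0$ as a form on the spectral subspace of some neighbourhood of $p$.
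\end{proposition}
\begin{proof}
Otherwise there are unit vectors $\Psi_n$, with spectra shrinking to $p$, such that $\lim\la\Psi_n,S\Psi_n\ra\le\bp^2/p^0$. Form the weight with $\chi_n=1$ and with $T_n\to\infty$ slowly. By \eqref{rho},
\[
\int q\,d\varrho=p,\qquad\int\bq^2/q^0\,d\varrho\le\bp^2/p^0 .
\]
This is the case of equality in the Cauchy-Schwarz inequality, so $\varrho$ lives on the ray through $p$. By Proposition~\ref{shell} it is carried by the countable set of points on this ray with masses in $\Sigma$. It remains to show that $p$ is a finite sum of such points.

Take $0\le\chi\in C_0^\infty$ whose translates by $\mathbb Z^3$ sum to one. Dilate this partition of unity by $r$, shift it at random, and colour its members independently with $K$ colours. Let $\chi^b$ be the sum of the members of colour $b$. Measure the $P[\chi^b]$ jointly in the time average of $\Psi_n$. As $n\to\infty$ and then $r\to\infty$, the outcomes $p_b$ sum to $p$. They lie in $V_+$ by Corollary~\ref{gard}.

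Let $g$ be a monomial of degree $m\ge1$. Suppose each member of the partition is selected independently with probability $s$. The expectation of $g(P[\,\cdot\,])$, evaluated on the sum of the selected members, is a polynomial in $s$ of degree at most $m$. It is uniformly bounded on $[0,1]$, so its coefficients are bounded. The linear coefficient is $r^{-3}w(g(P[\chi_r]))$, which tends to $\int\chi^m\cdot\int g\,d\varrho$ by \eqref{rho}. Taking $s=1/K$, we find
\[
\mathbb E\sum_bg(p_b)=\int\chi^m\cdot\int g\,d\varrho+O(1/K).
\]
Let $\chi$ approach the indicator of the unit cube, and let $K\to\infty$. Then the measures $\mathbb E\sum_bp_b^0\delta_{p_b}$ converge weakly to $q^0\varrho$.

Choose a finite set $F$ of atoms of $\varrho$ with $\varrho(F^c)<1/4$, and let $\eps>0$. Eventually the following holds with positive probability: all $p_b$ with $p_b^0\ge\mu_0/2$ are within $\eps$ of $F$, and the others have total energy at most $\eps$. So $p$ is within $c\eps$ of a sum of at most $2p^0/\mu_0$ elements of $F$. Letting $\eps\to0$ shows that the mass of $p$ lies in $\mathcal T$, a contradiction.
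\end{proof}

\section{A propagation estimate}\label{propsec}

In this section $\theta$ may also be the sum $\theta_++\theta_-$ of the tensors of two commuting physical representations with a common $\hat U$. We write $\bD=\partial_t+i[\hat H,\cdot\,]$.

Fix $E$, a direction $e$, a number $v\in\R$ and $\eps>0$. Write $x_1=x\cdot e$ and $P^1=e\cdot\bP$. Functions of $y$ are evaluated at $y=x_1/t$. Take $\delta_0,f,\kappa$ from Theorem~\ref{lg} for the energy $E+3$ and $N=2$. Let $f_1\in C_0^\infty$ equal one on $[0,E+1]$ and vanish above $E+2$.

Put $\lambda=c_1/\eps$ with $c_1$ large, and $d=\eps/n$ with $n$ so large that $\lambda d\le\delta_0/100$. Let $\phi$ be smooth and convex, with $\phi(y)=|y|$ for $|y|\ge d/10$. For integers $|\alpha|\le n$ set
\[
a_\alpha=v+\alpha d,\qquad\phi_\alpha=\phi(\cdot-a_\alpha),\qquad\Sigma_\alpha=\{|x_1/t-a_\alpha|\le d/8\}.
\]
Let also $\phi_*=(1+y^2)^{1/2}$. Define the bounded operators
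\[
X_\alpha=H[\phi_\alpha-\phi_*]^f,\qquad V_\alpha=\big(H[\phi_\alpha-y\phi_\alpha']+P^1[\phi_\alpha']\big)^f,\qquad W_\alpha=V_\alpha-V_*-X_\alpha,
\]
where $V_*$ is defined like $V_\alpha$ with $\phi_*$. Their commutators are $O(1/t)$. Conservation and symmetry of $\theta$ give
\begin{equation}\label{DX}
t\bD X_\alpha=W_\alpha,\qquad t\bD V_\alpha=A_\alpha:=\big(\theta^{11}[\phi_\alpha'']-2\theta^{01}[y\phi_\alpha'']+\theta^{00}[y^2\phi_\alpha'']\big)^f .
\end{equation}

For a smooth function $u$ supported in $\{|s_\alpha|<\lambda d^2\text{ for all }\alpha\}$ put
\begin{gather*}
r_u(\xi)=\int\max_\alpha\big(\xi_\alpha-\lambda\alpha^2d^2-s_\alpha\big)\,u(s)\,ds,\\
Q^u=r_u(X)+\sum_\alpha\partial_\alpha r_u(X)(V_\alpha-X_\alpha).
\end{gather*}
Fix $u\ge0$ with $\int u=1$. Fix $u'$ of the same kind with $u'\ge u+\sum_\alpha|\partial_\alpha u|$. Put $M_\alpha=Q^{\partial_\alpha u}$. Since $r_{\partial_\alpha u}=\partial_\alpha r_u$ and $\sum_\alpha\partial_\alpha r_u=1$, we have $\sum_\alpha M_\alpha=1+O(1/t)$.

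\begin{proposition}\label{prop}
Let $L^u=\sum_{\alpha,\beta}W_\alpha\,\partial_\alpha\partial_\beta r_u(X)W_\beta$ and $K=L^{u'}+ct^{-1/2}$, with $c$ large. For $\Psi\in\cK_E$:
\begin{enumerate}
\item $|M_\alpha\Psi|_{\Sigma_\alpha}+|L^{\partial_\alpha u}\Psi|_{\Sigma_\alpha}\le ct^{-1}\|\Psi\|$.
\item For $\tilde u=u,u',\partial_\alpha u$ we have $t\bD Q^{\tilde u}\Psi=L^{\tilde u}\Psi+O(t^{-1})\|\Psi\|$ and $\pm L^{\tilde u}\le K$.
\item $\int_1^\infty\la\Psi_t,K\Psi_t\ra\,dt/t\le c\|\Psi\|^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call $\alpha$ \emph{active} at $\xi$ if it attains the maximum for some admissible $s$. The function $\partial_\alpha r_{\tilde u}$ and its derivatives vanish unless $\alpha$ is active.

If $\alpha=\pm n$ is active, then $|\xi_{\pm n}-\xi_{\pm(n-1)}|\ge\lambda\eps d$. For large $c_1$ this contradicts the bound $\|X_\alpha-X_{\alpha-1}\|\le cd$. If any other $\alpha$ is active, then
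\[
\xi_{\alpha+1}+\xi_{\alpha-1}-2\xi_\alpha\le6\lambda d^2 .
\]
Now $\phi_{\alpha+1}+\phi_{\alpha-1}-2\phi_\alpha\ge d\chi_\alpha$ for a cutoff $\chi_\alpha$ for $\Sigma_\alpha$ at scale $td/8$. So Corollary~\ref{gard} gives
\[
d\,H[\chi_\alpha]^f\le X_{\alpha+1}+X_{\alpha-1}-2X_\alpha+o(1).
\]
For two representations the same bound holds for each of $H_\pm[\chi_\alpha]^f$.

Let $g$ be a smooth function which vanishes unless $\alpha$ is active. Since $6\lambda d<\delta_0/2$, Subsection~\ref{calc} gives $(1-\kappa(H[\chi_\alpha]^f))g(X)=O(1/t)$. By Theorem~\ref{lg}(1),
\begin{equation}\label{empty}
|g(X)f_1(\hat H)\Phi|_{\Sigma_\alpha}\le ct^{-1}\|\Phi\|\qquad\text{for all }\Phi .
\end{equation}
This proves (1).

By \eqref{DX}, and because $\sum_\beta\partial_\alpha\partial_\beta r_{\tilde u}=0$,
\[
t\bD Q^{\tilde u}=L^{\tilde u}+\sum_\alpha\partial_\alpha r_{\tilde u}(X)A_\alpha+O(1/t).
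\]
On $\cK_E$ we may insert $f_1(\hat H)$ in front of $A_\alpha$. Since $\phi_\alpha''$ is supported in $\Sigma_\alpha$, the adjoint of the resulting term is $O(1/t)$ by \eqref{empty}. The functions $r_{u'\pm\tilde u}$ are convex, so $\pm L^{\tilde u}\le K$. This proves (2). Since $Q^{u'}$ is bounded, (3) follows by integration.
\end{proof}

\begin{corollary}\label{distr}
On $\cH_c$ the strong limits $\sH(\phi)=\lim_{t\to\infty}e^{itH}H[\phi_t]e^{-itH}$ exist for all bounded continuous $\phi$ on $\R^3$. They commute with each other and with $U$. On $\cH_E$ their joint spectrum consists of positive measures on the closed unit ball with finitely many atoms and no continuous part.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop} and the Cauchy-Schwarz inequality, $e^{itH}Q^ue^{-itH}$ converges strongly on $\cH_{E-1}$. Moreover $t\bD r_u(X)=Q^u-r_u(X)-V_*+O(1/t)$. So the difference of the operators $r_u(X)$ for two values of $v$ converges too, in the Heisenberg picture, being a Ces\`aro mean.

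Now $r_u(X)=H[|y-v|-\phi_*]^f+O(\eps)+o(1)$, and $\eps$ is arbitrary. So the limits exist for $|y-v|-|y|$, and trivially for constants. These functions span a dense subspace of $C([-\infty,\infty])$.

By locality, $|\Psi_t|_{\{|x|\ge(1+\eps)t\}}\to0$ for $\Psi\in\cP\Omega$, and hence for all $\Psi\in\cH_c$. On a ball, sums of functions of $x\cdot e$ with varying $e$ are dense in the continuous functions. So all the limits exist. Commutativity follows from Lemma~\ref{comm}, and positivity from Corollary~\ref{gard}.

By Theorem~\ref{lg}(1), a measure in the joint spectrum which gives mass less than $\delta_0$ to a neighbourhood of a point vanishes near that point. So it is a finite sum of atoms.
\end{proof}

\section{Separation of clusters}\label{sepsec}

Let $(\pi,\cK,U)$ be a normalized physical representation, and fix a direction $e$ as before. Let $1_\pm$ be the indicator of $\{\pm x_1>0\}$.

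\subsection{Pushing two half-spaces apart}
\begin{proposition}\label{push}
For all $E$ and $N$ there is a Hilbert space $\tilde\cK$ with commuting physical representations $\pi_\pm$ and a common $\hat U$. It carries a representation of $\pi(\fA)'$ commuting with both. For large $k$ there are contractions $J_k:\cK_E\to\tilde\cK$ which intertwine $\pi(\fA)'$ and have the following properties.

Let $\Phi,\Psi\in\cK_{E-1}$ be unit vectors, and put
\[
\eta=|\Phi|_S+|\Psi|_S+k^{-N},\qquad S=\{|x_1|\le(3k)^{10}\}.
\]
\begin{enumerate}
\item $J_k$ has transfer $O(1/k)$, and $\|(\hat P^\mu J_k-J_kP^\mu)\Psi\|\le c\eta/k$.
\item $\|\theta_\pm^{\mu\nu}[h]J_k\Psi-J_k\theta^{\mu\nu}[1_\pm h]\Psi\|\le c\eta\|h\|_\infty$.
\item Let $A_\pm\in\fA(\cO_{k^{21}})$ be localized in $\{\pm x_1>k^{10}+|t|\}$, let $Y\in\pi(\fA)'$, and let all three have norm at most one. Then
\[
|\la J_k\Phi,\pi_-(A_-)\pi_+(A_+)YJ_k\Psi\ra-\la\Phi,A_-A_+Y\Psi\ra|\le c\eta .
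\]
\item $\|(J_{k+1}-J_k)\Psi\|\le c\eta$.
\end{enumerate}
\end{proposition}
\begin{proof}
We apply Theorem~\ref{lg} with a very large order, and take $f=1$ on a correspondingly large interval. We write $\approx$ for equality up to $O(k^{-N'})$, where $N'$ is much larger than $N$.

Put $w_k=k^{10}$, $s_k=2(w_{k+1}-w_k)$ and $R_k=k^8$. Call a vector \emph{$k$-empty} if $|\Psi|_{\{|x_1|\le w_k+k^9\}}\approx0$. By Theorem~\ref{lg}(3), it is enough to prove the estimates for $2k$-empty vectors, with $\eta=k^{-N}$. For (1) this uses the bound on the transfer, which is proved below.

Let $\sigma$ be smooth, with $\sigma(y)=\operatorname{sgn}y$ for $|y|\ge1/2$. Put $G=P^1[\sigma(x_1/w_k)]^f$. Let $\kappa_k$ be the operator $\kappa_X$ for $X=\{|x_1|\le w_k\}$ at scale $R_k$. Let $T_k$ be the average of the translates of $e^{-is_kG}\kappa_k$, formed as at the end of the proof of Theorem~\ref{lg}. It is a contraction with transfer at most $k^{-8/3}$.

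\emph{One push.} Let $|\Psi|_{\{|x_1|\le w\}}\approx0$ for some $w\ge w_k$, and put $\Psi^s=e^{-isG}\Psi$ for $0\le s\le s_k$. Since $s_k/w_k=O(1/k)$, Lemma~\ref{comm}(3) lets us ignore the energy cutoff in $G$.

Let $\psi_s=\psi(|x_1|-s)$, where $\psi$ falls from one to zero on $[w-R_k,w]$. On $\supp\nabla\psi_s$ the function $\sigma$ is locally constant. So Lemma~\ref{comm}(2) gives
\[
\partial_sH[\psi_s]+i[G,H[\psi_s]]\approx i[G,H]=-\theta^{11}[\partial_1\sigma(x_1/w_k)] .
\]
By Theorem~\ref{lg}(2), the right side applied to $\Psi^s$ has norm at most $cw_k^{-1}\|H[\psi_s]\Psi^s\|$, up to negligible terms. Gronwall's inequality and Theorem~\ref{lg}(2) now yield
\begin{equation}\label{widen}
|\Psi^s|_{\{|x_1|\le w+s-3R_k\}}\approx0 .
\end{equation}
As $s_k\sim20k^9$, the range of $T_k$ consists of $(k+1)$-empty vectors.

The commutators $[P^\mu,G]$ are integrals of $\theta$ over the empty slab. So $e^{-isG}$ commutes with $P^\mu$ on $k$-empty vectors, up to negligible terms. For such vectors we obtain
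\[
T_k\Psi\approx e^{-is_kG}\Psi,\qquad P^\mu T_k\Psi\approx T_kP^\mu\Psi .
\]

Next let $h$ be bounded, and let $h^s$ be its translate by $se$. Then, for $k$-empty $\Psi$,
\begin{equation}\label{onepush}
\theta[1_\pm h^{\pm s_k}]T_k\Psi\approx T_k\theta[1_\pm h]\Psi .
\end{equation}
Indeed, the part of $h$ on $\{\pm x_1\le w_k+k^9/2\}$ contributes negligibly to both sides, by \eqref{widen}. On the remaining part $G$ acts as $\pm P^1$, by Lemma~\ref{comm}(2).

For the same reason $G$ acts on the operators $A_\pm$ as $\pm P^1$, in matrix elements between vectors of bounded energy. Hence
\begin{equation}\label{onepushA}
\la T_k\Phi,A_-(-s_ke)A_+(s_ke)YT_k\Psi\ra\approx\la\Phi,A_-A_+Y\Psi\ra .
\end{equation}
This also holds at all later stages, for the correspondingly translated $A_\pm$.

\emph{Infinitely many pushes.} Let $\tilde\cK$ be the ultrapower of $\cK$, and put $\pi_\pm(A)=(A(\pm2w_ne))_n$. These representations are physical, and they commute by locality. Let $U_\pm$ be generated by $P_\pm=\theta_\pm^{0\,\cdot}[1]$. Define
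\[
J_k\Psi=U_+(2w_ke)U_-(-2w_ke)\,(T_{n-1}\cdots T_k\Psi)_n .
\]
The transfers of the $T_j$, $j\ge k$, add up to $O(1/k)$, and the errors of the individual pushes are summable. This gives (1), and (3) follows from \eqref{onepushA}. From \eqref{onepush} we get (2) for compactly supported $h$, and then for all $h$ by strong limits.

For (4), note that $\Psi^s$ is $(k+1)$-empty by \eqref{widen}. So (2) gives $J_{k+1}G\Psi^s\approx(P_+^1-P_-^1)J_{k+1}\Psi^s$. Integrating in $s$,
\[
J_{k+1}T_k\Psi\approx U_+(s_ke)U_-(-s_ke)J_{k+1}\Psi .
\]
By the definition of $J_k$, this is (4).
\end{proof}

\subsection{The Deift-Simon operator}
Fix $a\in\R$, an energy bound, and a smooth $0\le\chi\le1$ which equals one near $a$. Let $\cK^a$ be the space of vectors $\Psi$ obeying the energy bound for which $H[\chi(x_1/t)]\Psi_t\to0$. With $k=\lfloor t^{1/20}\rfloor$ put
\[
J_t^b=\hat U(bte)J_kU(bte)^*,\qquad b\in\R .
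\]
Here $J_k$ is constructed for a sufficiently high energy and $N=100$. In the next theorem $1_\pm$ refers to the plane $x_1=at$.

\begin{theorem}\label{DS}
For $\Psi\in\cK^a$ the limit $W\Psi=\lim_{t\to\infty}e^{it\hat H}J_t^a\Psi_t$ exists. The map $W$ is isometric, intertwines $\pi(\fA)'$, and satisfies $WP=\hat PW=(P_++P_-)W$. Uniformly in $|h|\le1$,
\begin{equation}\label{Wtheta}
\|\theta_\pm[h](W\Psi)_t-J_t^a\theta[1_\pm h]\Psi_t\|\to0 .
\end{equation}
For $\Phi,\Psi\in\cK^a$ and $c>1$,
\begin{equation}\label{WA}
\la W\Phi,\pi_-(A_-(t))\pi_+(A_+(t))YW\Psi\ra-\la\Phi,A_-(t)A_+(t)Y\Psi\ra\to0 .
\end{equation}
This holds uniformly over contractions $Y\in\pi(\fA)'$ and contractions $A_\pm$ localized over $\{|x|\le ct,\ \pm(x_1-at)\ge t/c\}$.
\end{theorem}
\begin{proof}
Use Section~\ref{propsec} with $v=a$, with $E$ one unit above the energy bound, and with $\eps$ so small that all $\Sigma_\alpha$ lie well inside $\{\chi=1\}$. Choose the parameters so that Proposition~\ref{prop} holds both in $\cK$ and in $\tilde\cK$. Operators in $\tilde\cK$, formed with $\theta_++\theta_-$, carry a tilde.

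We show that $F(t)=e^{it\hat H}J_t^{a_\alpha}M_\alpha\Psi_t$ converges. By Proposition~\ref{prop}(1), Proposition~\ref{push} applies to $M_\alpha\Psi_t$ with $\eta=O(1/t)$. The jumps of $F$ at the times $t=k^{20}$ are therefore summable. Between them, Proposition~\ref{push}(1) and Proposition~\ref{prop}(2) give
\[
F'(t)=t^{-1}e^{it\hat H}J'L^{\partial_\alpha u}\Psi_t+O(t^{-21/20}),\qquad J'=J_t^{a_\alpha}\kappa(H[\chi_\alpha]^f)f_1(H).
\]

By Theorem~\ref{lg}(1) and Proposition~\ref{push}(2), $J'$ intertwines each $X_\beta$ and $W_\beta$ with its counterpart in $\tilde\cK$, up to $O(1/t)$. Hence $J'K-\tilde KJ'=O(1/t)$. Since $K,\tilde K\ge ct^{-1/2}$ for a suitable choice of the constant in $K$, the integral formula for the square root gives $J'K^{1/2}-\tilde K^{1/2}J'=O(t^{-1/2})$. Thus, for $\tilde\Phi\in\tilde\cK_E$,
\[
|\la\tilde\Phi_t,J'L^{\partial_\alpha u}\Psi_t\ra|\le c\big(\|\tilde K^{1/2}\tilde\Phi_t\|+t^{-1/2}\|\tilde\Phi\|\big)\|K^{1/2}\Psi_t\| .
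\]
Proposition~\ref{prop}(3), used in both spaces, shows that the projection of $F(t)$ onto $\tilde\cK_E$ is Cauchy. The rest of $F(t)$ tends to zero, by the bound on the transfer of $J_k$.

The operator $M_\alpha$ commutes with $H[\chi]$ up to $O(1/t)$. So by Theorem~\ref{lg}, $M_\alpha\Psi_t$ is within $o(1)$ of a vector $\Psi'$ with $|\Psi'|_{\{|x_1/t-a|\le2\eps\}}=O(t^{-5})$. Integrating Proposition~\ref{push}(1) along the translation from $at$ to $a_\alpha t$ gives $(J_t^{a_\alpha}-J_t^a)\Psi'\to0$. Summing over $\alpha$ proves that $W\Psi$ exists.

The remaining statements follow from Proposition~\ref{push}(1)--(3), since $\eta\to0$ for the vectors $\Psi_t$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{final}

Let $K_1,\dots,K_n$ be closed balls in $\R^3$ such that each $K_j$ is strictly separated by a plane from all $K_l$ with $l>j$. Let $\mathcal E\subset\cH_E$ be the spectral subspace on which the measure of Corollary~\ref{distr} consists of exactly one atom in each $K_j$.

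Every finite set of points can be enclosed in such balls with rational data. The zero measure corresponds to $H=\sH(1)=0$, that is, to the vacuum. So $\Omega$ and countably many subspaces $\mathcal E$ span $\cH_E$. Each $\mathcal E$ is invariant under $U$ and all $\sH(\phi)$.

Apply Theorem~\ref{DS} to $\mathcal E$ and the first plane. On the range of $W$ we have $\hat P-P_\pm=P_\mp$, which is bounded. So by Proposition~\ref{gap} both representations can be normalized on the subspace generated by this range.

By \eqref{Wtheta}, the representation on the side of $K_2,\dots,K_n$ has asymptotically no energy near the second plane. We apply Theorem~\ref{DS} to it, regarding the other representation as part of its commutant. After $n-1$ steps we have commuting normalized physical representations $\pi_1,\dots,\pi_n$ and an isometry $W$ on $\mathcal E$ with $WU=U_1\cdots U_nW$. For $n=1$ we take the vacuum representation and $W=1$.

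Let $V_j\supset K_j$ be the open convex cells cut out by the successive planes. By \eqref{WA}, condition (2) of Definition~\ref{out} holds for every $\Psi\in\mathcal E$, with $\psi=W\Psi$.

Let $E_j$ and $v_j$ be the weight and the position of the atom in $K_j$. These are commuting operators on $\mathcal E$. By \eqref{Wtheta}, for $\psi=W\Psi$ and bounded continuous $\phi$,
\begin{equation}\label{atom}
e^{itH_j}H_j[\phi_t]e^{-itH_j}\psi\to WE_j\phi(v_j)\Psi .
\end{equation}
Also, $\pi_j$ has asymptotically no energy in $\{|x|\ge3t/2\}$. So by Theorem~\ref{lg}(2), all components of $\theta_j$ vanish asymptotically on $\{|x|\ge2t\}$.

Take $\phi\in C_0^\infty$ equal to $1$, $y^l$ or $|y|^2$ for $|y|\le2$. The conservation law gives, respectively, on $e^{-itH_j}\psi$ and in the Heisenberg picture,
\[
H_j[\phi_t]=H_j+o(1),\qquad \frac d{dt}\,tH_j[\phi_t]=P_j^l+o(1),\qquad \frac{d^2}{dt^2}\,t^2H_j[\phi_t]=2S_j+o(1).
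\]
Comparing with \eqref{atom}, we find $H_jW=WE_j$ and $\bP_jW=WE_jv_j$. We also find
\[
\lim_{t\to\infty}\frac2{t^2}\int_0^t(t-s)\la e^{-isH_j}\psi,S_je^{-isH_j}\psi\ra\,ds=\la\psi,\bP_j^2H_j^{-1}\psi\ra .
\]
The range of $W$ is invariant under the spectral projections of $P_j$. So Proposition~\ref{mourre} shows that it has no spectrum of $P_j$ with mass outside the countable set $\mathcal T$.

Hence the commuting operators $E_j(1-v_j^2)^{1/2}$ on $\mathcal E$ have pure point spectrum. Their eigenvalues are positive, by Proposition~\ref{gap} and because $E_j>0$. Their joint eigenvectors span $\mathcal E$, and they are outgoing $n$-particle states. The statement for incoming states follows by reflecting spacetime. \qed

\medskip
\noindent\emph{Proof of Proposition~\ref{HR}.} Here $\cK=\cH^{\otimes n}\otimes\mathcal M$ for a multiplicity space $\mathcal M$. Let $B_{j,t}^*$ be Haag-Ruelle operators, as in \cite[Sect.~6]{DG14}, which create vectors $\Psi_j$ of mass $\mu_j$ with velocities in $V_j$. We take their transfers close to the mass shells.

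Up to $O(t^{-\infty})$ these operators are localized over $tK_j$ at time $t$, for compact $K_j\subset V_j$. They are uniformly bounded on each $\cH_E$. Replacing a local approximant $B$ by $B(1+\eps B^*B)^{-1}$, we may therefore use them in Definition~\ref{out}(2). For $\Xi_t=B_{1,t}\cdots B_{n,t}\Psi$ this gives
\[
\la\Xi_t,U(a)\Xi_t\ra\to\|\la\Psi_1\otimes\dots\otimes\Psi_n|\psi\ra\|^2_{\mathcal M}\qquad\text{for all }a .
\]
By (G), $\Xi_t$ is asymptotically parallel to $\Omega$. So the right side is the squared overlap of $\Psi$ with the Haag-Ruelle state of $\Psi_1,\dots,\Psi_n$. Summing over orthonormal bases, we see that the projection of $\Psi$ onto the Haag-Ruelle states has norm at least $\|\psi\|=\|\Psi\|$. \qed

\appendix
\section{Some technical proofs}

We prove Proposition~\ref{int}. The estimates are proved in $\cH$ as operator inequalities. For bounded $X$ they pass to all physical representations, and general $X$ follows by taking limits.

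Fix $\beta=9/10$. There are functions $g$ with $|g(a)|\le ce^{-|a|^\beta}$ whose Fourier transforms are compactly supported cutoff functions, namely Gevrey cutoffs. Call $D\in\fA$ a \emph{detector of size $n$} if $0\le D\le1$, $D\Omega=0$, and
\[
\dist(D,\fA(\cO_r))\le ce^{-b(r-n)_+^\beta}\qquad\text{for all }r .
\]

\begin{lemma}\label{core}
A detector of size $n\ge1$ satisfies $\|D\|_{1,E}\le cn^k$. For $\delta\le cn^{-10}$ there is a probability measure on $\cB_\delta$ such that, as forms on $\cH_E$,
\[
D[1_X]\le c\delta^{-k}\,\mathbb E\,(B^*B)[1_{X_{\delta^{-2}}}]+c_N\delta^N .
\]
\end{lemma}

The proof compares the energy and the momentum which a measurement of a small power of $D$ transfers to a state. It is a variant of the $f$-sum rule argument of many-body physics.

\begin{proof}
\emph{Step 1: fractional powers.} Let $\sN=c_0\int e^{-\la a\ra^\beta}D(a)d^4a$, where $\la a\ra=(1+|a|^2)^{1/2}$ and $c_0$ is such that $\sN\le1$. Then $\sN\Omega=0$, $\sN(a)\le e^{|a|^\beta}\sN$ and $\pm\dot\sN\le\sN$. Also $D\le c\sN$ on $\cH_E$, since $D=D_g$ there for a suitable $g$. For $\alpha\le\alpha_0=1/(4n)$ put $Y=\sN^\alpha$. Then $Y\Omega=0$.

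For small complex $a$ the operator $\sN(a)$ is analytic and has non-negative real part. The resolvent formula for the power then shows that $Y(a)$ is analytic and bounded, uniformly in $\alpha$.

For positive operators, $\|A^\alpha-B^\alpha\|\le\|A-B\|^\alpha$ \cite{An88}. So $Y$ is within $ce^{-b\alpha r^\beta}$ of $\fA(\cO_r)$, for some $b>0$. Interpolation with the bound on second derivatives gives, with a smaller $b$,
\begin{equation}\label{A1}
\|[Y(x),\partial_\mu Y]\|\le ce^{-b\alpha|x|^\beta}.
\end{equation}

We claim next that
\begin{equation}\label{A2}
\dot Y^2\le cY^2,\qquad\pm i[Y,\dot Y]\le c\alpha^2Y^2 .
\end{equation}
We may replace $\sN$ by $\sN+\eps$ and let $\eps\to0$ at the end. Write $\dot\sN=\sN^{1/2}F\sN^{1/2}$ with $\|F\|\le1$. Let $\varsigma$ be the derivation $\operatorname{ad}\log\sN$. The formula for the derivative of a function of an operator gives
\[
\dot Y=\big(k_1(\varsigma)F\big)Y,\qquad[Y,\dot Y]=Y\big(k_2(\varsigma)F\big)Y,
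\]
where
\[
k_1(s)=\frac{e^{\alpha s}-1}{2\sinh(s/2)},\qquad k_2(s)=(1-e^{-\alpha s})k_1(s).
\]
The functions $k_1/\alpha$ and $k_2/\alpha^2$ are bounded in Schwartz space, which proves \eqref{A2}.

Let $Z_x=i[Y(x),\dot Y]$. By \eqref{A2} and operator monotonicity, $Z_x^2\le ce^{2\alpha|x|^\beta}Y^2$. The same holds with $Y(x)$ in place of $Y$ on the right. Use $|Z_x|\le\|Z_x\|^{1-s}|Z_x|^s$ and \eqref{A1}. For a small fixed $s\in(0,1)$ and a smaller $b$ we get
\begin{equation}\label{A3}
|Z_x|\le ce^{-b\alpha|x|^\beta}Y^s,\qquad|Z_x|\le ce^{-b\alpha|x|^\beta}Y(x)^s .
\end{equation}

\emph{Step 2: the Sobolev inequality.} Let $\Phi\in\cH_{E+2}$ be a unit vector, and let $A=Y[h]$ with $h$ real. For $|v|=1$, positivity of $P_v$ in the vector $e^{-iA}\Phi$ and \eqref{A1} give
\[
0\le2(E+2)+\la\Phi,i[A,P_v]\Phi\ra+c\alpha^{-3/\beta}\|h\|_2^2 .
\]
Optimize over $h$, and subtract the results for $\pm v$. This shows that $x\mapsto\la\Phi,Y(x)\Phi\ra$ has a gradient of $L^2$-norm at most $c\alpha^{-5/3}$. The function vanishes at infinity, so its $L^6$-norm obeys the same bound.

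Let $h_\ell$ be the normalized indicator of the centred cube of side $\ell=\alpha^{-5}$. Then
\begin{equation}\label{A4}
\|\Pi_{E+2}Y[h_\ell]\Pi_{E+2}\|\le c\alpha^{-5/3}\ell^{-1/2}\le c\alpha^{2/3}.
\end{equation}

\emph{Step 3: a recursive inequality.} Let $\rho>0$ be an even Schwartz function on $\R$, decreasing in $|t|$, with $\int\rho^2=1$ and $\supp\hat\rho\subset[-1,1]$. Put $\tau=100\ell$. Let $0\le\rho_1\le1$ be a function on $\R^3$ with Fourier transform supported in $|\bq|\le1/\tau$. For a unit vector $\Psi\in\cH_E$ set
\[
\varpi(t,x)=\tau^{-1/2}\rho(t/\tau)\rho_1(x),\qquad w_\alpha(A)=\int\varpi(a)^2\la\Psi,A(a)\Psi\ra\,d^4a .
\]
Assume that $w_\alpha(Y^s)<\infty$. Let $\sigma(dq)$ be the squared norm of the Fourier transform of $a\mapsto\varpi(a)Y(a)\Psi$. Its total mass is $w_\alpha(Y^2)$, and it is supported in $V_+-(2E+1,0)$.

For a real even function $\psi(\bq)$, compute $\int\psi\,q^0d\sigma$ by Plancherel's theorem. The term with $\rho'$ is purely imaginary and drops out. What remains is an integral of the commutators $Z_x$ against the Fourier transform of $\psi$. So \eqref{A2} and \eqref{A3} give
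\begin{equation}\label{A5}
\Big|\int q^0d\sigma\Big|\le c\alpha^2w_\alpha(Y^2),\qquad
\Big|\int\psi\,q^0d\sigma\Big|\le c\|\psi\|_1\alpha^{-10/3}w_\alpha(Y^s).
\end{equation}

Now use maximum norms, and put $\mu(q)=(|\bq|/2-q^0)_+$. Then $|q|\le2q^0+3\mu$. Let $\ell_1=c_2\alpha^{-2}$ with $c_2$ small, and put
\[
\psi(\bq)=\min(\ell,|\bq|^{-1})\,1(|\bq|\le1/\ell_1).
\]
Then $\|\psi\|_1\le c\ell_1^{-2}$, and $(\ell_1+\psi)|q|\ge1$ for $|q|\ge1/\ell$. Hence
\[
\tfrac12\le1(|q|<1/\ell)+2(\ell_1+\psi)q^0+6\ell\mu\,1\big(\mu>1/(12\ell)\big).
\]
We integrate this against $\sigma$ and estimate the terms.

The first term is at most $4\|\Pi_{E+2}Y[h_\ell]\Pi_{E+2}\|\,w_\alpha(Y)$, by the Cauchy-Schwarz inequality. The term with $\ell_1q^0$ is absorbed into the left side, by \eqref{A5}. The term with $\psi q^0$ is at most $c\alpha^{2/3}w_\alpha(Y^s)$.

The set $\{\mu>1/(12\ell)\}\cap\supp\sigma$ is bounded. It is covered by the six half-spaces $q_v<-1/(12\ell)$, where $v$ is plus or minus one half of a coordinate vector. The weight $\varpi$ shifts transfers only by $O(1/\tau)$. So the last term is at most $c\ell\sum_vw_\alpha(B_v^*B_v)$. Here $B_v$ is a smeared version of $Y$ with compact transfer in $\{q_v\le-1/(48\ell)\}$, it is $\ell$-localized, and its norm is at most $\ell^k$. With \eqref{A4} we obtain
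\begin{equation}\label{A6}
w_\alpha(\sN^{2\alpha})\le c\alpha^{2/3}w_\alpha(\sN^{s\alpha})+c\ell\sum_vw_\alpha(B_v^*B_v).
\end{equation}

\emph{Step 4: iteration.} Let $\alpha_j=\alpha_0(s/2)^j$ and $n_j=w_{\alpha_j}(\sN^{2\alpha_j})$. On positive operators $w_{\alpha_j}\le cw_{\alpha_{j+1}}$, since $\rho$ is monotone. So \eqref{A6} bounds $n_j$ by $c\alpha_j^{2/3}n_{j+1}$ plus the terms with $B_v$.

First take $\rho_1=1$ and $\Psi=F\Omega$, with $F\in\cP$ bounded. By locality, $n_j\le c_F\alpha_j^{-k}$. Buchholz's estimate \cite[Lemma~2.2]{Bu90} says that
\[
\|B^*B\|_{1,E}\le m\int\|[B^*,B(x)]\|\,d^3x
\]
if every product of $m+1$ translates of $B$ annihilates $\cH_E$. For $B_v$ this holds with $m=O(\ell)$. Therefore $n_j\le c\alpha_j^{2/3}n_{j+1}+c\alpha_j^{-k}$.

The products $\prod_{i<j}c\alpha_i^{2/3}$ decay faster than any power of $\alpha_j$. So $n_0\le c\alpha_0^{-k}$, with $c$ independent of $F$. Finally $D\le c\sN\le c\sN^{2\alpha_0}$ on $\cH_E$, and $\sN\le e\,\sN(t)$ for $|t|\le1$. This gives the first claim, by density of the vectors $F\Omega$. The same argument gives $n_j\le c\alpha_j^{-k}$ for all unit vectors $\Psi\in\cH_E$.

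For the second claim, let $\rho_1$ be the convolution of $1_{X_{1/\delta}}$ with a non-negative band-limited bump function at scale $1/\delta$. Iterate \eqref{A6} as long as $\tau\le1/\delta$. There are at least $c\log(1/\delta)$ steps with $\alpha_j\le\delta^{1/10}$, so the remainder is $O(\delta^\infty)$. The contributions from $|t|>\delta^{-2}$ and from $x\notin X_{\delta^{-2}}$ are $O(\delta^\infty)$ too. The remaining time translates of the $B_v$, divided by $\delta^{-k}$, belong to $\cB_\delta$.
\end{proof}

\noindent\emph{Proof of Proposition~\ref{int}.} Let $C\in\cC$ be symmetric, with transfer in a ball of radius less than one. Choose a real Gevrey cutoff $g$ whose Fourier transform is supported in that ball and such that $C=C_g$.

Let $A_n\in\fA(\cO_n)$ be the differences of successive self-adjoint approximants of $C$. Put $C_n=(A_n)_g-\omega_0((A_n)_g)$. Then $C=\sum_nC_n$, $C_n\Omega=0$, $\|C_n\|\le cn^k$ and $\|C_n\|_E=O(n^{-\infty})$.

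H\"older continuous functions are operator H\"older continuous \cite{AP10}. So $|C_n|^{1/2}$ and $|C_n|$ are $cn^k$ times detectors of size $n$. For $\Psi\in\cH_E$ we have $C_n\Psi\in\cH_{E+1}$, and therefore
\[
\|C_n\Psi\|^2\le\|C_n\|_{E+1}\la\Psi,|C_n|\Psi\ra .
\]
H\"older's inequality, with $1=\frac23\cdot\frac12+\frac13\cdot2$, now gives
\[
\||C_n|\|_{1,E}\le\|C_n\|_{E+1}^{1/2}\,\||C_n|^{1/2}\|_{1,E}=O(n^{-\infty}).
\]
This proves (1) for $C$. An element of $\cL$ is a finite sum of operators $L_i\in\cL$ whose transfers have small diameter, and $L_i^*L_i\in\cC$. So (1) holds for $\cL$ as well.

For (2) use
\[
|\la\Phi,C_n[h]\Psi\ra|^2\le\la\Phi,|C_n|[1]\Phi\ra\,\la\Psi,|C_n|[1_X]\Psi\ra,\qquad|h|\le1_X .
\]
Apply Lemma~\ref{core} to the terms with $n\le c\delta^{-1/10}$. The other terms sum to $O(\delta^\infty)$.

For (3) let $L=F(C_n)$ and $L_j=L_{g_j}$. Here $g_j$ is an approximate identity obtained by scaling a Gevrey cutoff. Then $L_j\in\cL$, and $K_j=(L-L_j)^*(L-L_j)$ tends to zero in norm. The operators $K_j^{1/2}$ are bounded multiples of detectors of a fixed size. Since $K_j\le\|K_j\|^{1/2}K_j^{1/2}$, Lemma~\ref{core} gives $\|K_j\|_{1,E}\to0$. \qed

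\end{document}
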